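\documentclass{amsart}
\usepackage{amsmath,amssymb}

\title{The Yoneda algebra of holonomic $D$-modules is Koszul}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\ext{\operatorname{Ext}}
\def\hom{\operatorname{Hom}}
\def\tor{\operatorname{Tor}}
\def\soc{\operatorname{soc}}
\def\MTM{\operatorname{MTM}}
\def\ihom{R\mathcal{H}om}
\def\pt{\mathrm{pt}}
\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\DD{{\mathbb D}}
\def\PP{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\cA{{\mathcal A}}
\def\cK{{\mathcal K}}
\def\cM{{\mathcal M}}
\def\EE{{\mathbf E}}
\def\one{{\mathbf 1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\begin{abstract}
Let $D$ be the Weyl algebra in $n$ variables over a field
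$K\subseteq\C$. We prove that the Ext algebra of all simple holonomic
$D$-modules is Koszul. In particular, every higher extension between
simple holonomic modules is a sum of products of first extensions
between simple holonomic modules, and all relations among such products
follow from those in $\ext^2$. The same is true on smooth affine
varieties, on projective homogeneous varieties and over function fields,
and for regular holonomic modules and perverse sheaves. We also give a
smooth projective surface on which it fails.
\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a subfield of $\C$ and let
$D=K\langle x_1,\dots,x_n,\partial_1,\dots,\partial_n\rangle$. A
holonomic $D$-module has finite length, so it is assembled from simple
ones by extensions. These extensions and the obstructions to iterating
them lie in the graded ring
\[
E=\bigoplus_{i\ge0}E^i,\qquad E^i=\bigoplus_{S,T}\ext^i_D(S,T).
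\]
Here $S$ and $T$ run through the simple holonomic modules, one from each
isomorphism class, and multiplication is the Yoneda product.

Each summand of $E$ is finite dimensional. Oaku, Takayama and Tsai
\cite{OTT} showed how to compute its dimension. Tsai and Walther
\cite{TW} showed how to compute a basis, and how to represent each class
by an exact sequence built from a free resolution. Their algorithms treat
one pair $(S,T)$ and one degree at a time. In this paper we show how all
these groups fit together: the degrees $i\le2$ determine the rest.

The statement makes sense on any smooth variety $X$ over $K$. Let
$\cA(X)$ denote either the category of holonomic $D_X$-modules or the
category of regular holonomic ones. This choice is fixed throughout. Let
$E=E(X)$ be the Ext algebra of the simple objects of $\cA(X)$, and put
\[
R=\ker(E^1\otimes E^1\longrightarrow E^2),
\]
with tensor products taken over the semisimple ring $E^0$. We call $E$
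\emph{Koszul} if $\tor^E_a(E^0,E^0)$ is concentrated in degree $a$ for
every $a$.

\begin{theorem}\label{thm-main}
Let $X$ be a smooth variety over $K$ which is either affine, or projective
and homogeneous under an algebraic group. Then $E(X)$ is Koszul. In
particular, for all $i\ge2$ the Yoneda product induces an isomorphism
\begin{equation}\label{eqn-quadratic}
(E^1)^{\otimes i}\Big/\sum_{a+b=i-2}(E^1)^{\otimes a}\otimes R\otimes
(E^1)^{\otimes b}\ \stackrel{\simeq}{\longrightarrow}\ E^i .
\end{equation}
\end{theorem}

The Weyl algebra is the case $X=\A^n$. For $K=\C$, the regular case and
the Riemann--Hilbert correspondence give the same theorem for the category
of all algebraically constructible perverse sheaves of $\C$-vector spaces
on $X$. A hypothesis on $X$ is needed. We give a smooth projective surface
for which (\ref{eqn-quadratic}) is not surjective when $i=2$.

\medskip
The closest earlier result is Beilinson's theorem \cite{Be}. It says that
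every class in $E^i$ is represented by an exact sequence of holonomic
modules. The images of the maps in that sequence are arbitrary holonomic
modules, so the theorem gives neither generators nor relations for $E$.

Koszulity is known for certain fixed stratifications. The basic case is
the Schubert stratification of a flag variety, due to Beilinson, Ginzburg
and Soergel \cite{BGS}; see \cite{Br,Vy} for toric varieties and
triangulated spaces. The argument of \cite{BGS} rests on the purity of
the Ext groups between simple objects. In our situation these groups are
not pure, and the Ext algebra of a fixed stratification need not be
Koszul. It is essential that all simple modules take part.

Theorem \ref{thm-main} also has a counterpart in Galois cohomology. If a
field contains a primitive $\ell$-th root of unity, then its mod $\ell$
cohomology ring is quadratic by the norm residue theorem \cite{Vo}.
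Positselski has conjectured that it is Koszul \cite{PV,Po}. We obtain
statements of both kinds for the differential Galois group of a function
field.

\medskip
Our proof uses the weights supplied by Mochizuki's mixed twistor
$D$-modules \cite{Mo1,Mo2}, which we quote. The main step is a sharpening
of Beilinson's theorem. An Ext class of degree at least two, from a
semisimple module to a module of weights $\le w$, dies in a larger module
of weights $\le w+1$. The weight of the class itself plays no role.

In Section 2, we give a criterion for Koszulity which involves only Ext
groups of degree at least two. In Section 3, we prove the weight bound for
the delta module by cutting with a hyperplane. In Section 4, we transfer
the bound to all semisimple modules by an integral transform. In Section
5, we prove Theorem \ref{thm-main} and use it to describe iterated
extensions. In Section 6, we treat systems with rational function
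coefficients. In Section 7, we give the projective counterexample. The
appendix states the results that we use from \cite{Be,Mo1,Mo2}.

\subsection{Notation}
Varieties are smooth, quasi-projective and equidimensional. We write
$\bar K$ for the algebraic closure of $K$ in $\C$, and homogeneity is only
required over $\bar K$. All $D$-modules are quasi-coherent left modules.
If $S$ is coherent, then $\ext^i(S,-)$ commutes with filtered colimits.

The ring $E$ has no unit, but it has the orthogonal idempotents
$e_S=\mathrm{id}_S$. An $E$-module is always assumed to be the sum of the
images of these idempotents. For a $D_X$-module $N$ we have the graded
right $E$-module
\[
\EE(N)=\bigoplus_S\ext^\bullet(S,N).
\]
If $N$ is a direct sum of simple objects of $\cA(X)$, then $\EE(N)$ is
projective and generated in degree $0$. The shift $\langle j\rangle$
raises degrees by $j$.

We normalize the functors $f^*,f_*,f_!,f^!$ on holonomic complexes as for
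constructible sheaves, and write $\DD$ for duality. With $\Delta$ the
diagonal,
\[
A\otimes B=\Delta^*(A\boxtimes B),\qquad
\ihom(A,B)=\Delta^!(\DD A\boxtimes B).
\]
The unit for $\otimes$ on $Z$ is $\one=\mathcal O_Z[-\dim Z]$. Cohomology
$H^j$ is that of complexes of $D$-modules, so it corresponds to perverse
cohomology. We say that $A$ \emph{lies in degrees} $\ge k$ if $H^jA=0$ for
$j<k$.

We use the following standard facts (see \cite{HTT}). External products
and \'etale inverse images are exact. If $f$ is affine, then $f_!$ preserves
complexes in degrees $\ge k$. If a closed embedding $i$ is
non-characteristic for $M$, then the canonical map
$i^*M\otimes i^!\one\to i^!M$ is an isomorphism.

\subsection{Mixed modules}
To a variety $Z$ over $\bar K$ the appendix attaches an abelian category
$\cM(Z)$ of \emph{mixed modules}. A mixed module has an underlying
holonomic module on $Z_\C$ and a finite weight filtration $W$. Pure
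objects have semisimple underlying modules, and the complexification of a
semisimple object of $\cA(Z)$ underlies a pure object of weight $0$. The
functors above lift to $D^b\cM$.

A complex $A$ has \emph{weights} $\le w$ if each $H^jA$ has weights
$\le w+j$, and similarly for weights $\ge w$. Thus $A[1]$ has weights
$\le w+1$ if $A$ has weights $\le w$. The functors $f^*$ and $f_!$
preserve upper bounds on weights, and such bounds add under $\otimes$.

A \emph{mixed morphism} is a morphism in $D^b\cM$. An \emph{ordinary
morphism} is a morphism of the underlying complexes in the derived
category of $D$-modules. Unless they carry the subscript $\cM$ or $\MTM$,
the groups $\hom$ and $\ext$ consist of ordinary morphisms. A mixed
morphism is an isomorphism as soon as it is one in the ordinary sense.

\section{Basic Criterion}

The following criterion holds on any variety $X$. Its proof is modelled on
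the homological arguments by which Positselski relates Koszulity to
Bogomolov's conjecture \cite{Po}. The point for us is that nothing is
required of $\ext^1$.

\begin{theorem}\label{thm-criterion}
Suppose that for each simple $T\in\cA(X)$ there is a chain of
$D_X$-modules $0=I_{-1}\subseteq I_0\subseteq I_1\subseteq\cdots$ with the
following properties.
\begin{enumerate}
\item Each $G_j=I_j/I_{j-1}$ is a direct sum of simple objects of
$\cA(X)$, and $T$ is a summand of $G_0$.
\item The map $\ext^i(S,I_j)\to\ext^i(S,I_{j+1})$ is zero for all simple
$S\in\cA(X)$, all $j$ and all $i\ge2$.
\end{enumerate}
Then $E(X)$ is Koszul.
\end{theorem}

\begin{proof}
Put $I_j=0$ for $j<0$. The extension $I_j/I_{j-2}$ defines a class in
$\ext^1(G_j,G_{j-1})$, and two consecutive classes have product zero.
Composition with them is the differential $d$ of a complex of projective
graded $E$-modules
\[
P_\bullet:\quad\cdots\to\EE(G_2)\langle2\rangle\to
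\EE(G_1)\langle1\rangle\to\EE(G_0)\to0 .
\]
We claim that $H_j(P_\bullet)$ is concentrated in degrees $j$ and $j+1$.

Let $x\in\ext^i(S,G_j)$ with $i\ge2$ and $dx=0$. The boundary of $x$ in
$\ext^{i+1}(S,I_{j-1})$ maps to $dx=0$, so it comes from
$\ext^{i+1}(S,I_{j-2})$. By (2) it vanishes. Hence $x$ lifts to some
$y\in\ext^i(S,I_j)$. By (2) again, $y$ is the boundary of some
$z\in\ext^{i-1}(S,G_{j+1})$. Then $x=dz$, which proves the claim.

Now replace $P_\bullet$ by the direct sum of these complexes over all $T$.
Let $P^+_\bullet$ be its part of positive internal degree. The quotient
$B=P_\bullet/P^+_\bullet$ is an $E^0$-module placed in homological and
internal degree $0$. By (1), every simple $E^0$-module is a summand of
$B$.

We show by induction on $a$ that $\tor^E_a(E^0,E^0)$ vanishes in degrees
$>a$. It suffices to show this for $\tor_a^E(B,E^0)$. There is an exact
sequence
\[
H_a(P_\bullet\otimes_EE^0)\longrightarrow\tor_a^E(B,E^0)\longrightarrow
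H_{a-1}(P^+_\bullet\otimes^L_EE^0).
\]
The left term is concentrated in degree $a$. The right term is filtered by
subquotients of the groups $\tor^E_b(H_j(P_\bullet^+),E^0)$ with
$b+j=a-1$. By the claim, $H_j(P^+_\bullet)$ is an extension of two
$E^0$-modules placed in degrees $j$ and $j+1$. Since $b<a$, the induction
hypothesis puts these groups in degrees at most $b+j+1=a$. This completes
the induction.

Finally, the reduced bar complex shows that $\tor^E_a(E^0,E^0)$ vanishes
in degrees $<a$.
\end{proof}

\section{The delta module}

In this section $V=\A^r$, and $\delta=D/D\cdot\{x_1,\dots,x_r\}$ is the
simple module supported at the origin. We treat this case first because
the general case will be reduced to it. We begin with a formal lemma,
valid on any variety. Its first part is familiar from mixed Hodge modules
\cite[Section 4.5]{Sa}.

\begin{lemma}\label{lem-weights}
Let $A\in D^b\cM(Z)$ have weights $\le w$.
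\begin{enumerate}
\item Every mixed morphism from $A$ to a complex of weights $\ge w+1$ is
zero.
\item If $A$ lies in degrees $\ge0$, then there are $N\in\cM(Z)$ of
weights $\le w$ and a mixed morphism $A\to N$ which is injective on $H^0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) it suffices to prove that $\ext^k_\cM(A,B)=0$ when $A,B\in\cM(Z)$
are pure of weights $a,b$ with $a<b+k$. This is clear for $k\le0$. For
$k=1$, an extension is split by $W_a$ if $a<b$. If $a=b$ it is pure, hence
semisimple.

For $k\ge2$, write a given class as $e'e''$ with $e'\in\ext^1_\cM(Q,B)$
and $e''\in\ext^{k-1}_\cM(A,Q)$. Since $\ext^1_\cM(W_bQ,B)=0$, the class
$e'$ comes from $Q/W_bQ$. By induction on $k$ we have
$\ext^{k-1}_\cM(A,Q/W_bQ)=0$. Hence $e'e''=0$.

For (2), represent $A$ by a complex $A^0\to A^1\to\cdots$ in $\cM(Z)$. The
projection $A\to A^0$ is a chain map and is injective on $H^0$. Its
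composite with $A^0\to A^0/W_wA^0$ vanishes by (1), so it lifts to
$N=W_wA^0$.
\end{proof}

\begin{lemma}\label{lem-hyperplane}
Let $M\in\cM(V)$ have weights $\le w$. Then there is a monomorphism
$M\to M'$ in $\cM(V)$ such that $M'$ has weights $\le w+1$ and
$\ext^k(\delta,M)\to\ext^k(\delta,M')$ is zero for all $k\ge2$.
\end{lemma}

\begin{proof}
We may assume $r\ge1$. We first show that a general hyperplane $H$ through
the origin is non-characteristic for $M$ away from the origin. Let
$\Lambda\subset V\times V^*$ be a component of the characteristic variety.
We need that
\[
\{(x,\ell)\in\Lambda\mid x\ne0,\ \ell(x)=0\}
\]
does not dominate $V^*$. If $\ell(x)$ is not identically zero on
$\Lambda$, this set has dimension less than $r$. Suppose then that
$\ell(x)=0$ on $\Lambda$. Since $\Lambda$ is conic and Lagrangian, the
form $\sum\ell_a\,dx_a$ vanishes on it, and hence so does
$\sum x_a\,d\ell_a$. If $\Lambda$ dominates $V^*$, then the $d\ell_a$ are
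generically independent on $\Lambda$. Thus $x=0$ on $\Lambda$, and the set
is empty.

Choose such a hyperplane $i:H\to V$ defined over $\bar K$. Consider the
mixed morphism
\[
B:=i^*M\otimes i^!\one\longrightarrow i^!M .
\]
Its source has weights $\le w$ and lies in degrees $1$ and $2$. Its target
lies in degrees $0$ and $1$. Away from the origin it is an isomorphism, so
there both complexes lie in degree $1$.

Put $Q=H^1B$, which has weights $\le w+1$. Let $C$ be the cone of the
composite $Q[-1]\to B\to i^!M$. It is supported at the origin and lies in
degrees $0$ and $1$. By Kashiwara's equivalence, $\hom(\delta,C[k])=0$ for
$k\ge2$. Therefore the mixed morphism $\epsilon:i_*Q\to M[1]$ adjoint to
this composite induces surjections
\[
\ext^{k-1}(\delta,i_*Q)\longrightarrow\hom(\delta,i^!M[k])=
\ext^k(\delta,M),\qquad k\ge2 .
\]
Let $0\to M\to M'\to i_*Q\to0$ be the extension with class $\epsilon$. The
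surjections above are its boundary maps, so $M'$ has the required
properties.
\end{proof}

\begin{example}
Let $M=\C[x,y]$ be placed in weight $0$. For the line $y=0$ the
construction gives $M'=\C[x,y,y^{-1}]$, with $M'/M$ simple of weight $1$.
The group $\ext^2(\delta,M)=\C$ dies in $M'$, because $y$ acts invertibly
there.
\end{example}

We need a version of the lemma for complexes.

\begin{proposition}\label{prop-delta}
Let $A\in D^b\cM(V)$ have weights $\le w$, and let $\xi:\delta\to A$ be an
ordinary morphism. Then $\xi$ factors as $\delta\to L\to A$, where
$L\in D^b\cM(V)$ has weights $\le w$ and lies in degrees $\ge-1$, the
first arrow is ordinary, and the second is mixed.
\end{proposition}

\begin{proof}
If $A$ lies in degrees $\ge-1$, take $L=A$. Otherwise let $A$ lie in
degrees $\ge-k$ with $k\ge2$. Lemma \ref{lem-weights}(2), applied to
$A[-k]$, gives a mixed morphism $A\to N[k]$ which is injective on
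$H^{-k}$, where $N$ has weights $\le w-k$. Choose $N\subseteq N'$ as in
Lemma \ref{lem-hyperplane}, and form the triangle
\[
N'[k-1]\longrightarrow A'\longrightarrow A\longrightarrow N'[k]
\]
in $D^b\cM(V)$. The complex $N'[k-1]$ has weights $\le w$, hence so does
$A'$. The last arrow is injective on $H^{-k}$, so $A'$ lies in degrees
$\ge-k+1$. The image of $\xi$ in $\ext^k(\delta,N')$ is zero, so $\xi$
lifts to $A'$. We conclude by induction on $k$.
\end{proof}

\section{Semisimple modules}

In this section $X$ is as in Theorem \ref{thm-main}, and we regard it as a
variety over $\bar K$. Given a pure module $S$ on $X$, we construct an
integral transform from an affine space to $X$ whose value on $\delta$ has
$S$ as a summand. Its kernel is a family of deformations of $S$. One set
of parameters moves $S$ around $X$, and a second set controls the
behavior at infinity. The first set is provided by the following lemma.

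\begin{lemma}\label{lem-move}
There are a variety $Y$ and morphisms
\[
p,q:Y\to X,\qquad g:Y\to\A^r,\qquad h:Y\to\A^m
\]
with the following properties.
\begin{enumerate}
\item The map $(p,q):Y\to X\times X$ is smooth, and $p$ is affine.
\item The map $(g,q):Y\to\A^r\times X$ is \'etale.
\item The map $(g,h):Y\to\A^r\times\A^m$ is proper.
\item The fiber $g^{-1}(0)$ has an open and closed subset on which $p$ and
$q$ agree and map isomorphically to $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $X$ is closed in $\A^r$. Since $X$ is affine, its tangent
bundle has a complement $N$ in the trivial bundle $X\times\A^r$. Put
\[
Y=\{(x,y,\nu)\mid x,y\in X,\ \nu\in N_y,\ T_xX\oplus N_y=\A^r\},
\]
and let $p=x$, $q=y$ and $g=x-y+\nu$. Then $Y$ is the nonvanishing locus
of a determinant in a vector bundle over $X\times X$. So it is affine, and
(1) holds. For fixed $y$, the differential of $g$ is the sum map
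$T_xX\oplus N_y\to\A^r$, which gives (2). Any closed embedding $h$ gives
(3). The map $x\mapsto(x,x,0)$ is a section of the separated \'etale map
$q:g^{-1}(0)\to X$, which gives (4).

Suppose that $X$ is projective and that $G$ acts transitively on it.
Choose an affine neighborhood $G_0$ of the identity, an \'etale map
$G_0\to\A^r$ sending the identity to $0$, and a closed embedding
$G_0\to\A^m$. Put $Y=G_0\times X$, and let $g$ and $h$ be induced by these
two maps. Let $p(\gamma,y)=\gamma y$ and $q(\gamma,y)=y$. Then $(p,q)$ is
smooth by transitivity. The automorphism
$(\gamma,y)\mapsto(\gamma,\gamma y)$ turns $p$ into the projection to $X$,
so $p$ is affine. Properties (2)--(4) are immediate.
\end{proof}

For the second set of parameters we use the function
$(1+u\cdot x)^\lambda$ with $\lambda\in\Q$, which is trivial at $u=0$.
Kernels of this type occur in Katz's middle convolution \cite{Ka} and in
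the Radon transform of \cite{DE}. For an invertible function $f$, we write
$\cK(f^\lambda)$ for the rank one connection $\mathcal Of^\lambda$, placed
in the same degree as $\one$. It is pure of weight $0$, and its tensor
inverse is $\cK(f^{-\lambda})$.

\begin{lemma}\label{lem-clean}
Let $F$ be a bounded holonomic complex on $Z\times\A^m$. Put
\[
U=\{(z,x,u)\in Z\times\A^m\times\A^m\mid 1+u\cdot x\ne0\},
\]
and let $\pi(z,x,u)=(z,x)$ and $\rho(z,x,u)=(z,u)$. Set
$F_\lambda=\pi^*F\otimes\cK((1+u\cdot x)^\lambda)$. Then
$\rho_!F_\lambda\to\rho_*F_\lambda$ is an isomorphism for all $\lambda$
outside finitely many classes modulo $\Z$.
\end{lemma}

\begin{proof}
Let $j:U\to Z\times\PP^m\times\A^m$ be the inclusion. It suffices to show
that $j_!F_\lambda\to j_*F_\lambda$ is an isomorphism. Write $x_a=t_a/t_0$
in homogeneous coordinates and put $s=t_0+u_1t_1+\dots+u_mt_m$. Then
$1+u\cdot x=s/t_0$, and $U$ is given by $t_0s\neq0$.

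The complement of $U$ is covered by the charts $t_a=1$ with $a\ge1$. In
such a chart we may use $s$ as a coordinate in place of $u_a$. Then $j$ is
the product of the inclusion $\{t_0\ne0\}$ in the variables $(z,t)$, the
inclusion $\{s\ne0\}$ in the line, and the identity of $\A^{m-1}$.
Moreover
\[
F_\lambda=(F\otimes\cK(t_0^{-\lambda}))\boxtimes\cK(s^\lambda)
\boxtimes\one .
\]
Both extension functors commute with external products. They agree on the
second factor if $\lambda\notin\Z$. By the existence of $b$-functions for
the cohomology modules of $F$, they agree on the first factor for all
$\lambda$ outside finitely many classes modulo $\Z$.
\end{proof}

\begin{proposition}\label{prop-transform}
Let $S\in\cM(X)$ be pure of weight $0$, and let $M\in\cM(X)$ have weights
$\le w$. There are an affine space $V$ and a functor
$\Psi:D^b\cM(V)\to D^b\cM(X)$ with right adjoint $\Phi$, lifting an
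adjoint pair on ordinary complexes, such that:
\begin{enumerate}
\item $\Psi$ preserves upper bounds on weights and lower bounds on
degrees;
\item $S$ is a direct summand of $\Psi(\delta)$ as an ordinary complex;
\item $\Phi(M)$ has weights $\le w$.
\end{enumerate}
\end{proposition}

\begin{proof}
With the data of Lemma \ref{lem-move}, put $V=\A^r\times\A^m$ and
\[
f=1+u\cdot h(y),\qquad Y'=\{(y,u)\in Y\times\A^m\mid f\ne0\}.
\]
Let $p',q':Y'\to X$ be induced by $p,q$, and let $g':Y'\to V$ send $(y,u)$
to $(g(y),u)$. For $\lambda\in\Q$ define
\begin{align*}
\Psi(L)&=p'_!\bigl({g'}^*L\otimes{q'}^*S\otimes\cK(f^{-\lambda})\bigr),\\
\Phi(N)&=g'_*\bigl(\ihom({q'}^*S,{p'}^!N)\otimes\cK(f^{\lambda})\bigr).
\end{align*}
These functors are adjoint, both on mixed and on ordinary complexes.

Each operation in $\Psi$ preserves upper bounds on weights. We have
${g'}^*L\otimes{q'}^*S=(g',q')^*(L\boxtimes S)$, and $(g',q')$ is
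\'etale, so this expression is exact in $L$. The twist by
$\cK(f^{-\lambda})$ is exact, and $p'$ is affine. This proves (1).

The complex ${g'}^*\delta$ is the direct image of the unit object on
$g^{-1}(0)\times\{0\}$, where $f=1$. The subset in Lemma
\ref{lem-move}(4) contributes the summand $S$ to $\Psi(\delta)$. This
proves (2).

For (3), note that
\[
\ihom({q'}^*S,{p'}^!M)=(p',q')^!(M\boxtimes\DD S).
\]
Since $(p',q')$ is smooth, this complex has weights $\le w$. So (3)
follows if we can replace $g'_*$ by $g'_!$ in the formula for $\Phi(M)$,
and this can be checked on ordinary complexes.

The displayed complex is the inverse image of a complex $F'$ on $Y$ which
does not depend on $\lambda$. Use the notation of Lemma \ref{lem-clean}
with $Z=\A^r$ and $F=(g,h)_*F'$. Then $g'=\rho\circ c$, where $c:Y'\to U$
is the base change of the proper map $(g,h)$. By proper base change and
the projection formula, the morphism from $g'_!$ to $g'_*$ becomes
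$\rho_!F_\lambda\to\rho_*F_\lambda$. We choose $\lambda\in\Q$ so that it
is an isomorphism.
\end{proof}

We can now prove the weight bound announced in the introduction.

\begin{theorem}\label{thm-efface}
Let $S\in\cM(X)$ be pure of weight $0$, and let $M\in\cM(X)$ have weights
$\le w$. Let $\xi\in\ext^i(S,M)$ with $i\ge2$. Then there is a
monomorphism $M\to M'$ in $\cM(X)$ such that $M'$ has weights $\le w+1$
and $\xi$ maps to zero in $\ext^i(S,M')$.
\end{theorem}

\begin{proof}
Choose $\Psi$ and $\Phi$ as in Proposition \ref{prop-transform}. Compose
$\xi$ with the projection $\Psi(\delta)\to S$. By adjunction we get an
ordinary morphism $\delta\to\Phi(M)[i]$, whose target has weights
$\le w+i$. By Proposition \ref{prop-delta} it factors through a mixed
morphism $L\to\Phi(M)[i]$, where $L$ has weights $\le w+i$ and lies in
degrees $\ge-1$. Going back by adjunction, we write $\xi$ as a composite
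\[
S\longrightarrow\Psi(\delta)\longrightarrow\Psi(L)
\stackrel{\varphi}{\longrightarrow}M[i]
\]
in which $\varphi$ is mixed. Complete $\varphi[-i]$ to a triangle
\[
\Psi(L)[-i]\longrightarrow M\longrightarrow A\longrightarrow\Psi(L)[1-i]
\]
in $D^b\cM(X)$. Then $\xi$ maps to zero in $\hom(S,A[i])$.

The complex $\Psi(L)[1-i]$ has weights $\le w+1$ and lies in degrees
$\ge i-2\ge0$. Hence $A$ has weights $\le w+1$ and lies in degrees $\ge0$,
and $M\to H^0A$ is injective. Lemma \ref{lem-weights}(2) gives a mixed
morphism $A\to M'$, injective on $H^0$, with $M'$ of weights $\le w+1$.
The composite $M\to A\to M'$ is the required monomorphism.
\end{proof}

\section{Extensions of holonomic modules}

In this section we prove the main theorem, and then explain what it says
about exact sequences and composition series.

\begin{proof}[Proof of Theorem \ref{thm-main}]
We construct the chains required by Theorem \ref{thm-criterion}. Let
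$T\in\cA(X)$ be simple. Its complexification $T_\C$ is semisimple, so it
underlies a pure object of weight $0$ in $\cM=\cM(X_{\bar K})$. Objects of
$\cM$ have finite length. Hence this object has an injective hull $I$ in
the category of ind-objects of $\cM$, and $I$ is the union of its
subobjects in $\cM$. It inherits a weight filtration. We have
$W_{-1}I=0$, since $W_{-1}I$ meets $T_\C$ trivially.

Let $I_j$ be the module underlying $W_jI$, regarded as a $D_X$-module by
restriction of scalars from $\C$ to $K$. Over $\C$, the quotient
$I_j/I_{j-1}$ is a union of modules underlying pure objects, so it is
semisimple. By the definition of $\cM$, each of its simple summands is a
summand of $S_\C$ for some simple $S\in\cA(X)$. Over $K$, such a summand
is a direct sum of copies of $S$. Also $I_0$ contains $T_\C$. This gives
condition (1).

Let $S\in\cA(X)$ be simple and $i\ge2$. A class in
$\ext^i(S,I_j)=\ext^i(S_\C,W_jI)$ comes from a subobject
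$M\subseteq W_jI$ lying in $\cM$. By Theorem \ref{thm-efface} it dies in
some $M'\supseteq M$ of weights $\le j+1$. Since $I$ is injective, the
inclusion of $M$ extends to a morphism $M'\to I$, and its image lies in
$W_{j+1}I$. This gives condition (2), so $E(X)$ is Koszul.

The groups $\tor_1^E(E^0,E^0)$ and $\tor_2^E(E^0,E^0)$ are the spaces of
minimal generators and minimal relations of $E$ over $E^0$. They are
concentrated in degrees $1$ and $2$, which is (\ref{eqn-quadratic}).
\end{proof}

For the rest of this section $X$ is as in Theorem \ref{thm-main}.

\begin{corollary}\label{cor-yoneda}
Let $M,N\in\cA(X)$ be semisimple and $i\ge1$. Every class in $\ext^i(M,N)$
is represented by an exact sequence
\[
0\to N\to Q_1\to\cdots\to Q_i\to M\to0
\]
in $\cA(X)$ in which the image of every map is semisimple.
\end{corollary}

\begin{proof}
By (\ref{eqn-quadratic}) the class is a finite sum of products of $i$
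first extensions between simple modules. Taking direct sums of the
intermediate modules turns it into a single product of first extensions
between semisimple modules. Now splice the corresponding short exact
sequences.
\end{proof}

\begin{example}
Let $D$ be the second Weyl algebra, let $f=x^3-xy+y^3/3$, and put
$S=K[x,y]$ and $T=K[x,y]e^f$. The leading form of $f$ has an isolated
critical point. Hence the de Rham cohomology of $K[x,y]e^{\pm f}$ is
concentrated in degree $2$, where it has dimension $4$. Thus
$\ext^2(S,T)=K^4$, while all four groups $\ext^1$ among $S$ and $T$
vanish. A factorization must therefore use a new simple module.

The operator $\partial_y$ is injective on $T$. Its cokernel $F$ is free
over $K[x]$ on $e^f$ and $ye^f$. We have
\[
(\partial_x-3x^2)e^f=-ye^f,\qquad \partial_ye^f=(y^2-x)e^f .
\]
So $F$ is the Airy module twisted by $e^{x^3}$, and
\[
N=F\boxtimes K[y]=D/D\cdot\{(\partial_x-3x^2)^2-x,\ \partial_y\}
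\]
is simple. For a module $G$ over the first Weyl algebra there is a natural
isomorphism $\ext^{i+1}(G\boxtimes K[y],T)\simeq\ext^i(G,F)$. Let
$\theta\in\ext^1(N,T)$ correspond to the identity of $F$. By naturality,
multiplication by $\theta$ is an isomorphism
\[
\ext^1(K[x],F)=\ext^1(S,N)\longrightarrow\ext^2(S,T).
\]
So every class in $\ext^2(S,T)$ factors through $N$.
\end{example}

We turn to iterated extensions. Write $\soc_jN$ for the socle series of
$N$, with $\soc_0N=0$. The \emph{Loewy length} of $N$ is the least $j$ for
which $\soc_jN=N$. Let $J(T)$ be the injective hull of a simple module $T$
among unions of objects of $\cA(X)$. Every object of $\cA(X)$ embeds in a
finite direct sum of such hulls. Put
\[
C_0=E^0,\qquad C_1=E^1,\qquad
C_j=\bigcap_{a+b=j-2}(E^1)^{\otimes a}\otimes R\otimes(E^1)^{\otimes b}.
\]
Thus $C_j$ consists of the combinations of strings of $j$ first extensions
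that are killed by multiplying any two adjacent positions. The next
theorem says that no further obstruction prevents such a combination from
occurring in a module. The passage from Koszulity to statements of this
kind is known for coalgebras and local rings \cite{PV,Se}.

\begin{theorem}\label{thm-socle}
Let $S,T\in\cA(X)$ be simple.
\begin{enumerate}
\item For all $j\ge0$,
\[
\hom\bigl(S,\ \soc_{j+1}J(T)/\soc_jJ(T)\bigr)\simeq e_TC_je_S .
\]
\item If $N\in\cA(X)$ has Loewy length $\le j$ and $i\ge1$, then each class
in $\ext^i(S,N)$ dies in some $N'\supseteq N$ in $\cA(X)$ of Loewy length
$\le j+1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $J=J(T)$, $N_j=J/\soc_jJ$ and $G_j=\soc N_j$. Call a graded $E$-module
\emph{linear} if its $\tor_a^E(-,E^0)$ is concentrated in degree $a$ for
all $a$. By Lemma \ref{lem-injective} we have $\EE(N_0)=e_TE^0$, which is
linear by Theorem \ref{thm-main}.

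Suppose that $\EE(N_j)$ is linear. Then it is generated in degree $0$. The
map $\EE(G_j)\to\EE(N_j)$ is bijective in degree $0$, so it is a
projective cover. The long exact sequence shows that
$\EE(N_j)\to\EE(N_{j+1})$ is zero and that
\[
0\to\EE(N_{j+1})\langle1\rangle\to\EE(G_j)\to\EE(N_j)\to0
\]
is exact. Hence $\EE(N_{j+1})$ is linear, and these conclusions hold for
all $j$.

The sequences splice to a resolution of $e_TE^0$ by the modules
$\EE(G_j)\langle j\rangle$. Let $V_j=\bigoplus_S\hom(S,G_j)$. Then
$V_0=e_TE^0$ and $V_1=e_TE^1$. For $j\ge2$, exactness in internal degree
$j$ gives
\[
V_j=\ker(V_{j-1}\otimes E^1\to V_{j-2}\otimes E^2).
\]
By induction $V_j=e_TC_j$, which proves (1).

For $i\ge1$ the boundary map $\ext^{i-1}(S,N_j)\to\ext^i(S,\soc_jJ)$ is
onto. Since $\EE(N_j)\to\EE(N_{j+1})$ is zero, so is the map
$\ext^i(S,\soc_jJ)\to\ext^i(S,\soc_{j+1}J)$. Now (2) follows by embedding
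$N$ in a finite direct sum of modules $\soc_jJ(T)$.
\end{proof}

\begin{remark}
Theorem \ref{thm-socle} concerns the layers of the socle series. The
category $\cA(X)$ itself need not be given by a quiver with homogeneous
quadratic relations. If it were, then so would be the subcategory of
iterated extensions of $\mathcal O_X$. Now remove the zero section from a
line bundle of degree one on a complex elliptic curve, and let $X$ be an
affine variety which is an affine space bundle over the result. Then
$\pi_1(X)$ is the Heisenberg group. The subcategory consists of its
unipotent representations, which are described by two generators and two
cubic relations.
\end{remark}

\section{Rational systems}

Let $F$ be the function field of any irreducible variety over $K$, and let
$D_F$ be its ring of $K$-linear differential operators. For
$F=K(x_1,\dots,x_n)$ this is the rational Weyl algebra. Let $E(F)$ be the
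Ext algebra of the simple $D_F$-modules of finite dimension over $F$. In
the regular case we take only those with regular singularities.

\begin{theorem}\label{thm-field}
The ring $E(F)$ is Koszul.
\end{theorem}

\begin{proof}
Choose a smooth affine $X$ with function field $F$, and let $X'$ run
through its nonempty affine open subsets. The simple objects of $\cA(X')$
are the nonzero restrictions of the simple objects of $\cA(X)$. These
restrictions remain pairwise non-isomorphic and keep their endomorphism
rings. The same holds for restriction to $F$. Moreover
\[
\ext^i_{D_F}(S_F,T_F)=\varinjlim_{X'}\ext^i(S|_{X'},T|_{X'}),
\]
as one sees from a resolution of $S$ by finitely generated free modules.
Hence the reduced bar complex of $E(F)$ is the filtered colimit of those
of the rings $E(X')$. By Theorem \ref{thm-main}, its $a$-th homology is
concentrated in degree $a$.
\end{proof}

Suppose that $K$ is algebraically closed. Then the finite dimensional
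$D_F$-modules are the representations of a proalgebraic group $G$, the
absolute differential Galois group of $F$. Let $G_u$ be its prounipotent
radical.

\begin{corollary}
The ring $H^\bullet(G_u,K)$ is Koszul. In particular it is generated by
$H^1$ and has quadratic relations.
\end{corollary}

\begin{proof}
Write $H=H^\bullet(G_u,K)$. By Beilinson's theorem and passage to the
limit, Ext groups of representations of $G$ agree with those over $D_F$.
Since $G/G_u$ is proreductive, for simple $S$ and $T$ we get
\[
\ext^i_{D_F}(S,T)=\hom_G(S,H^i\otimes T),
\]
compatibly with products. So the $(S,T)$-component of the bar complex of
$E(F)$ is obtained from the bar complex of $H$ by the exact functor
$\hom_{G/G_u}(S,-\otimes T)$. These functors together detect nonzero
representations of $G/G_u$, and the claim follows from Theorem
\ref{thm-field}.
\end{proof}

\section{A projective counterexample}

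Beilinson's theorem holds on every variety. In this section we show that
Theorem \ref{thm-main} does not. We take $K=\C$.

\begin{theorem}
There are a smooth projective surface $X$, simple regular holonomic
$D_X$-modules $S$ and $T$, and a class in $\ext^2(S,T)$ which is not a sum
of products $S\to N[1]\to T[2]$ with $N$ simple holonomic.
\end{theorem}

\begin{proof}
Let $\Gamma\subset SU(2,1)$ be a neat arithmetic lattice which is not
cocompact, and let $U$ be the quotient of the complex $2$-ball by
$\Gamma$. We use two compactifications of $U$ (see \cite{AMRT}). The
Baily--Borel compactification gives a locally closed embedding
$\iota:U\to\PP^d$ with finite boundary. The toroidal compactification $X$
is smooth and projective, and its boundary $i:Y\to X$ is a disjoint union
of elliptic curves.

In a suitable basis, the fundamental group of a punctured neighborhood of
a component of $Y$ consists of matrices
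\[
\begin{pmatrix}1&a&*\\0&1&-\bar a\\0&0&1\end{pmatrix}.
\]
Here $a$ runs through a lattice, which is the fundamental group of the
component. The loop around the component generates the infinite cyclic
subgroup $a=0$.

The standard representation of $\Gamma$ is irreducible by Borel's density
theorem. Let $S$ be the minimal extension to $X$ of the corresponding
regular connection, lifted to weight $0$, and let $T=\DD S$. Then
\[
i^*S=A[1],\qquad i^!T=B[-1],\qquad B=\DD A,
\]
where $A$ is the connection on $Y$ given by the invariants of the local
monodromy. On each component it has rank two and monodromy
$\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$. So it is
self-dual and not semisimple. Choose an ordinary isomorphism
$\phi:A\to B$. Note that $A$ has weights $\le-1$ and $B$ has weights
$\ge1$.

Ordinary Ext groups between mixed modules underlie objects of $\cM(\pt)$,
compatibly with composition. The localization triangle gives an exact
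sequence of such objects
\begin{equation}\label{eqn-local}
\ext^1(S|_U,T|_U)\longrightarrow\hom(A,B)
\stackrel{\kappa}{\longrightarrow}\ext^2(S,T).
\end{equation}
We will show that $\kappa(\phi)$ is the required class.

We claim first that $\ext^1(S|_U,N|_U)$ has weights $\le1$ for every pure
$N$ of weight $0$. Since $S|_U$ is a connection, the diagonal of $U$ is
non-characteristic for $\DD S\boxtimes N$. Hence
$F=\ihom(S|_U,N|_U)[2]$ lies in degree $0$ and has weights $\le2$. Its
minimal extension $\iota_{!*}F$ is a quotient of $H^0\iota_!F$, so it also
has weights $\le2$. The cone of $\iota_{!*}F\to\iota_*F$ has finite
support and lies in degrees $\ge0$. Therefore
\[
H^{-1}(\PP^d,\iota_{!*}F)\longrightarrow H^{-1}(U,F)=\ext^1(S|_U,N|_U)
\]
is onto. Its source has weights $\le1$, which proves the claim.

Now let $N$ be simple, lifted to weight $0$. If $N$ is not supported in
$Y$, then $i^!N$ lies in degrees $\ge1$. So $\ext^1(S,N)$ injects into
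$\ext^1(S|_U,N|_U)$ and has weights $\le1$. The same holds for
$\ext^1(N,T)=\ext^1(S,\DD N)$. All products through $N$ thus lie in
$W_2\ext^2(S,T)$. If $N$ is supported in $Y$, then by adjunction a product
through $N$ is the image under $\kappa$ of a composite $A\to N\to B$. Such
a composite takes values in $\soc B$.

Suppose that $\kappa(\phi)$ is a sum of products. Then there is an
ordinary map $\psi:A\to\soc B$ with $\kappa(\phi-\psi)\in W_2\ext^2(S,T)$.
By (\ref{eqn-local}), the claim and strictness, we get
$\phi-\psi\in W_2\hom(A,B)$. The evaluation map
$W_2\hom(A,B)\otimes A\to B$ is mixed, and its source has weights $\le1$.
So $\phi-\psi$ takes values in $W_1B$, which is pure and hence semisimple.
It follows that $B=\phi(A)\subseteq\soc B$, a contradiction.
\end{proof}

\section{Appendix}

Here we state the quoted results and define the categories $\cM(Z)$.

\subsection{Beilinson's theorem}
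By \cite{Be}, Yoneda Ext groups in $\cA(Z)$ agree with Ext groups of
$D_Z$-modules. Equivalently, for $M,N\in\cA(Z)$ and $i\ge1$, each class in
$\ext^i(N,M)$ dies in some $M'\supseteq M$ in $\cA(Z)$. The statement over
$K$ follows from that over $\bar K$ by restricting scalars from a finite
extension.

\begin{lemma}\label{lem-injective}
Let $J$ be a union of submodules in $\cA(Z)$, and suppose that
$\ext^1(S,J)=0$ for all simple $S\in\cA(Z)$. Then $\ext^i(N,J)=0$ for all
$N\in\cA(Z)$ and $i\ge1$.
\end{lemma}

\begin{proof}
A class comes from some $M\subseteq J$ in $\cA(Z)$, and it dies in some
$M'\supseteq M$. Since $\ext^1(M'/M,J)=0$, the inclusion of $M$ extends to
$M'$.
\end{proof}

\subsection{Mixed twistor modules}
For a complex variety $Z$, let $\MTM(Z)$ be the category of algebraic,
graded polarizable mixed twistor $D$-modules with purely imaginary
KMS-spectrum. The theory is due to Mochizuki, building on work of Simpson,
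Sabbah and Saito. We use only the following properties.

\begin{itemize}
\item[(T1)] The category $\MTM(Z)$ is abelian and has an exact faithful
functor to holonomic $D_Z$-modules. Each object has a finite increasing
filtration $W$, for which all morphisms are strict. The pure objects of a
given weight form a semisimple category.
\item[(T2)] The module underlying a pure object is semisimple. Every
semisimple holonomic module underlies a pure object of weight $0$.
\item[(T3)] The categories $D^b\MTM$ carry the functors $f^*$, $f_*$,
$f_!$, $f^!$, $\otimes$, $\ihom$, $\boxtimes$ and $\DD$, with the usual
adjunctions and canonical morphisms. These are compatible with those for
holonomic complexes.
\item[(T4)] The functors $f^*$ and $f_!$ preserve weights $\le w$, upper
bounds on weights add under $\boxtimes$, and $\DD$ exchanges weights
$\le w$ with weights $\ge-w$. If $f$ is smooth, then $f^!$ also preserves
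weights $\le w$. If $i$ is a closed embedding of smooth varieties, then
$i^!\one$ is pure of weight $0$. For $\lambda\in\Q$, the unitary
connections $\mathcal Of^{\pm\lambda}$ give mutually inverse objects
$\cK(f^{\pm\lambda})$ which are pure of weight $0$.
\end{itemize}

For (T1) see \cite[Chapters 7 and 14]{Mo2}, for (T2) see
\cite[Chapter 19]{Mo1}, and for (T3) see \cite[Chapter 14]{Mo2}. Property
(T4) is the usual formalism of weights. As in \cite[Section 4.5]{Sa}, it
results from the behavior of $W$ under projective direct image,
localization, external product and duality
\cite[Chapters 7, 11 and 13]{Mo2}.

\subsection{The categories $\cM(Z)$}
Let $Z$ be defined over $\bar K$. We define $\cM(Z)\subseteq\MTM(Z_\C)$ by
the condition that every composition factor of the underlying module has
the form $S_\C$ with $S\in\cA(Z)$ simple. This is a Serre subcategory, and
$\cM(\pt)=\MTM(\pt)$. The functors in (T3) preserve regularity and commute
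with extension of scalars on underlying complexes. So they preserve the
complexes with cohomology in $\cM$, and by the next lemma they act on
$D^b\cM$.

If $K=\C$ and $\cA$ consists of all holonomic modules, then $\cM=\MTM$ and
the lemma is not needed. This is the setting used for the proof in
Section 7.

\begin{lemma}
The natural functor identifies $D^b\cM(Z)$ with the full subcategory of
$D^b\MTM(Z_\C)$ of complexes with cohomology in $\cM(Z)$.
\end{lemma}

\begin{proof}
By the effaceability criterion \cite[Lemma 1.4]{Be}, it suffices to prove
the following. If $N\in\cM(Z)$ and $I$ is an injective ind-object of
$\cM(Z)$, then
\begin{equation}\label{eqn-colimit}
\varinjlim_{M\subseteq I}\ext^k_{\MTM}(N,M)=0\qquad\text{for }k\ge1,
\end{equation}
where $M$ runs through the subobjects of $I$ in $\cM(Z)$. Let
$C(N,M)\in D^b\cM(\pt)$ be the direct image of $\ihom(N,M)$ to a point.
Its $b$-th cohomology has underlying space $\ext^b(N,M)$.

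Represent $C(N,M)$ by a complex, and let $Q$ be its object of
$1$-cocycles. The morphism $Q\to C(N,M)[1]$ induces a surjection onto
$H^1C(N,M)$. By adjunction it corresponds to an extension of $Q\otimes N$
by $M$. This extension lies in $\cM(Z)$, so it splits when pushed out to
$I$. Hence the ordinary group $\ext^1(N,I)$ is zero for every
$N\in\cM(Z)$.

Regarded over $\bar K$, the module underlying $I$ is a union of objects of
$\cA(Z)$. For simple $S\in\cA(Z)$ we have $\ext^b(S,I)=\ext^b(S_\C,I)$,
and $S_\C$ lifts to $\cM(Z)$. By Lemma \ref{lem-injective} these groups
vanish for $b\ge1$. By induction on length, $\ext^b(N,I)=0$ for $b\ge1$.

Finally, consider the spectral sequence
\[
\ext^a_{\cM(\pt)}(\one,H^bC(N,M))\Longrightarrow\ext^{a+b}_{\MTM}(N,M).
\]
We have just seen that the terms with $b\ge1$ vanish in the colimit over
$M$. The ind-object $\varinjlim H^0C(N,M)$ represents the exact functor
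$Q\mapsto\hom_\cM(Q\otimes N,I)$, so it is injective. Thus the terms with
$b=0$ and $a\ge1$ vanish in the colimit as well. This proves
(\ref{eqn-colimit}).
\end{proof}

\end{document}
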